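\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\OPT}{\operatorname{OPT}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{\Large Unbounded Price of Stability in Undirected Network Design\\
via Hierarchical Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the price of stability of network design games with fair cost
sharing is unbounded in undirected graphs. Whether it is a constant has been
open since Anshelevich et al.\ (\emph{FOCS} 2004) introduced these games.

Our accounting resembles the analysis of online network design by Umboh
(\emph{SODA} 2015), who showed that greedy algorithms spend at most a constant
times the length scale on each part of a hierarchical decomposition. In the
opposite direction, we build games in which selfish players
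must spend at least a constant fraction of the length scale on each part. They
are forced to do so by a small set of additional players, shared among many
copies of the network, who destabilize any copy that is too cheap.

For games with $k$ players we obtain the following.
\begin{enumerate}
\item General games. There is an undirected game in which every pure Nash
equilibrium costs $\Omega(\log\log k/\log\log\log k)$ times the optimum. The best
previous lower bound was $348/155\approx 2.245$.
\item Broadcast games. The same lower bound holds for every global minimizer of
Rosenthal's potential. The previous bound, by Kawase and Makino, was
$\Omega(\sqrt{\log\log k})$.
\end{enumerate}
Together with a recent $O((\log\log k)^2)$ upper bound, the first result shows
that the price of stability of undirected network design is
$(\log\log k)^{\Theta(1)}$.
\end{abstract}

\section{Introduction}

We study network design by selfish players. There is a graph with edge costs, and
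each of $k$ players picks a path between her two terminals. The cost of an edge
is split equally among its users. A choice of paths is a \emph{(pure Nash)
equilibrium} if no player can lower her share by changing her own path. The
\emph{price of stability} is the ratio between the cost of the cheapest
equilibrium and the cost $\OPT$ of the cheapest network connecting all terminal
pairs.

Anshelevich et al.~\cite{ADK} proved that this ratio is at most
$H(k)=1+\frac12+\dots+\frac1k$, and that the bound is tight in directed graphs.
They left the undirected case open. Since then no undirected game with a ratio
above $2.25$ has been found, and constant upper bounds have been proved for
important special cases~\cite{BFM,FHP}. Our main contribution is to show that no
constant bound holds in general.

The proof combines two ideas. The first has a parallel in online network design.
Umboh~\cite{Umboh} analyzes a greedy algorithm against a hierarchically
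well-separated tree (HST) $T$ that the algorithm never sees. The optimum $\OPT(T)$
on the tree is a sum with one term for each cut of the hierarchical decomposition,
and the algorithm's cost is charged to these terms one cut at a time. The same
sum can serve as a lower bound. If every cut must be paid for by a separate piece
of the network, and each of $m$ levels contributes $\Omega(\OPT)$, then the network
costs $\Omega(m)\OPT$. It is not hard to arrange that a \emph{coalition} of players
gains by buying the piece that belongs to a given cut.

The difficulty is that equilibria are stable only against \emph{individual}
deviations. A heavily shared path is almost free for each of its users, so nobody
leaves it alone. The second idea is a catalyst that turns the profitable move of a
coalition into a sequence of profitable individual moves. It consists of extra
players, whom we call \emph{probes}. They load the new piece until the coalition
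follows them, and then they leave. Connecting the probes is far more expensive
than the rest of the network. But since they always leave, one set of probes can
serve any number of copies of the network, and their cost becomes negligible.

\subsection{Our Results}

All graphs are undirected and all players are unweighted. A game is a
\emph{multicast game} if all players have a common terminal, the root. It is a
\emph{broadcast game} if, in addition, every other vertex hosts a player.

\paragraph{General games.}
The best known lower bound on the price of stability was $348/155$, due to
Bil\`o, Caragiannis, Fanelli and Monaco~\cite{BCFM}. We replace it by a function
that grows with $k$.

\begin{theorem}\label{thm:main}
For every sufficiently large $k$, there is an undirected network design game with
$k$ players in which every pure Nash equilibrium costs
\[\Omega\!\left(\frac{\log\log k}{\log\log\log k}\right)\cdot\OPT .\]
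\end{theorem}

A recent preprint~\cite{RGR} proves that every undirected game with $k$ players
has price of stability $O((\log\log k)^2)$. So the worst-case price of stability
is $(\log\log k)^{\Theta(1)}$. We do not determine the exponent. Our probes need
two terminals each, so we also leave open whether the price of stability of
multicast games is a constant.

\paragraph{Potential minimizers.}
The upper bounds of~\cite{ADK,RGR} are obtained from a particular kind of
equilibrium, a global minimizer of Rosenthal's potential~\cite{Rosenthal}. Kawase
and Makino~\cite{KM} showed that all such minimizers can cost
$\Omega(\sqrt{\log\log k})\OPT$, even in broadcast games. The hierarchical part of
our argument, without any probes, improves their bound.

\begin{theorem}\label{thm:warm}
For every sufficiently large $k$, there is a broadcast game with $k$ players in
which every global minimizer of Rosenthal's potential costs
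$\Omega(\log\log k/\log\log\log k)\cdot\OPT$.
\end{theorem}

\paragraph{Our Techniques.}
We decompose a path into nested blocks on $m$ levels. Each block has a
\emph{bypass} between its ends, shorter by a factor $1-1/m$ than any route through
its sub-blocks, and a large group of \emph{residents} who travel between these
ends. If all residents use their bypasses, then every level costs a constant
fraction of the path. The groups grow so quickly with the level that all players
on lower levels act only as a small perturbation. This limits us to
$m=\Theta(\log\log k/\log\log\log k)$.

Each block has its own probes, which can enter any copy of the block through one
shared edge. Some of them, the \emph{loaders}, exit along the bypass and make it
cheap. Others, the \emph{sensors}, exit along the residents' old route, which is
expensive for them once the residents have left it. The shared edge couples the
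two kinds. We show that no probe stays in a copy where the residents use the
bypass, and that probes keep entering any other copy until the residents move.
Both statements hold for all equilibria, and not just for those reached by some
dynamics. A top-down induction on the decomposition completes the proof.

\subsection{Related Work}

Constant lower bounds for undirected games were given by Fiat et al.~\cite{Fiat}
($12/7$), by Christodoulou et al.~\cite{CCLPS} ($42/23$), and by Bil\`o et
al.~\cite{BCFM} ($348/155$ in general, $1.862$ for multicast and $1.818$ for
broadcast games). Superconstant lower bounds were known for weighted
players~\cite{Albers}.

For broadcast games, the upper bound was lowered to $O(\log\log k)$~\cite{Fiat},
to $O(\log\log\log k)$~\cite{LL}, and finally to a constant~\cite{BFM}. Freeman,
Haney and Panigrahi~\cite{FHP} extended the constant bound to multicast games in
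quasi-bipartite graphs. For all multicast games, Li~\cite{Li} proved
$O(\log k/\log\log k)$, which~\cite{RGR} improves to $O(\log\log k)$. For general
games, the improvements on $H(k)$ before~\cite{RGR} were in lower-order
terms~\cite{DFKM,MMM}.

We borrow several ingredients. HSTs are due to Bartal~\cite{Bartal}, and the
cut-by-cut accounting resembles that of~\cite{Umboh}. Unlike~\cite{Umboh}, we need no
probabilistic embedding, because we choose the decomposition ourselves. Our
recursive graphs are relatives of the diamond graphs of Imase and
Waxman~\cite{IW}. Giving the $j$-th player an outside option proportional to $1/j$
is the device behind the directed lower bound of~\cite{ADK}.

\paragraph{Roadmap.}
Section~\ref{sec:basics} collects definitions and two standard facts.
Section~\ref{sec:warm} proves Theorem~\ref{thm:warm} as a warm-up. We construct
the blocks in Section~\ref{sec:blocks}, and construct and analyze the probes in
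Section~\ref{sec:probes}. Section~\ref{sec:final} carries out the induction and
proves Theorem~\ref{thm:main}.

\section{Basics of Equilibria and HSTs}\label{sec:basics}

We use \emph{cost} and \emph{length} interchangeably for the number $c_e$ attached
to an edge. Player $i$ chooses a simple path $\pi_i$. The \emph{load} $n_e$ is the
number of paths containing $e$, and player $i$ pays $\sum_{e\in\pi_i}c_e/n_e$.
These payments add up to the cost of the network, $\sum_{e:n_e>0}c_e$. Rosenthal's
potential is $\Phi=\sum_e c_eH(n_e)$, where $H(0)=0$. When one player changes her
path, $\Phi$ changes by the same amount as her payment. Hence every minimizer of
$\Phi$ is an equilibrium.

The \emph{price} of a path $A$ for player $i$ is
$\sum_{e\in A}c_e/(n_e^{-i}+1)$, where $n_e^{-i}$ counts the users of $e$ other
than $i$. The next two lemmas are standard. We assume that all costs are positive.

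\begin{lemma}\label{lem:swap}
In an equilibrium, let $A$ be a subpath of $\pi_i$ and let $A'$ be any path with
the same ends. Then
\begin{equation}\label{eq:swap}
\sum_{e\in A\setminus A'}\frac{c_e}{n_e}\le
\sum_{e\in A'\setminus\pi_i}\frac{c_e}{n_e+1}.
\end{equation}
In particular, $i$ pays no more for $A$ than the price of $A'$.
\end{lemma}

\begin{proof}
The edge set $(\pi_i\setminus A)\cup A'$ contains a path between the terminals of
$i$. Switching to it saves at least the left side of~\eqref{eq:swap} and adds at
most the right side. For the last statement, add $\sum_{e\in A\cap A'}c_e/n_e$ to
both sides.
\end{proof}

\begin{lemma}[Consistency]\label{lem:cons}
In an equilibrium, two paths that contain the same two vertices have the same
subpath between them.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the two subpaths. By~\eqref{eq:swap},
$\sum_{A\setminus A'}c_e/n_e\le\sum_{A'\setminus A}c_e/(n_e+1)$, and the same holds
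with $A$ and $A'$ exchanged. Adding the two inequalities gives
$\sum_{A\triangle A'}c_e\bigl(\frac1{n_e}-\frac1{n_e+1}\bigr)\le0$, so $A=A'$.
\end{proof}

We use HSTs in the form given in~\cite{Umboh}. The leaves of an HST $T$ are the
terminals. An edge of level $j$ has length $2^{j-1}$, and the terminals below it
form a \emph{level-$j$ cut}, whose diameter is less than $2^j$. If all terminals
must be connected, then $\OPT(T)$ is the sum over $j$ of $2^{j-1}$ times the number
of level-$j$ cuts.

\section{Warm up: Potential Minimizers}\label{sec:warm}

Fix $m\ge2$ and put $\gamma=1-1/m$. The vertices are $0,1,\dots,2^m-1$, and $0$ is
the root. For $0\le j<m$, consecutive multiples of $2^j$ are joined by a
\emph{level-$j$ edge} of cost $(2\gamma)^j$. A vertex has \emph{level} $j$ if it is
an odd multiple of $2^j$. It hosts $B_j$ players, who must reach the root. Here
$B_0=1$ and $B_j=(3K_j)^m$ for $j\ge1$, where $K_j$ is the total number of players
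on levels below $j$. Note that $H(B_j)>m\ln(3K_j)>mH(K_j)$.

\paragraph{Analysis.}
The level-$0$ edges connect all vertices, so $\OPT<2^m$. The dyadic intervals of
$2^j$ vertices are the level-$j$ cuts of a binary HST $T$, and
$\OPT(T)=\sum_{j<m}2^{m-j}2^{j-1}=m2^{m-1}$. Each pair of sibling level-$j$ cuts
meets at one level-$j$ vertex. We show that this vertex pays for the pair.

\begin{lemma}\label{lem:warm}
In a minimizer of $\Phi$, every level-$j$ vertex is incident to a used level-$j$
edge.
\end{lemma}

\begin{proof}
This is clear for $j=0$. Suppose that it fails for a vertex $v$ of level $j\ge1$.
The path of a player at $v$ leaves the open interval $(v-2^j,v+2^j)$ through one of
its ends $v'$. Its subpath $A$ from $v$ to $v'$ stays between these two vertices
and uses only edges of level below $j$. So $c(A)\ge2^j\gamma^{j-1}$.

Let $x\ge B_j$ be the number of paths through $v$. All of them contain the root,
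so all of them contain $A$ by Lemma~\ref{lem:cons}. Any other path that uses an
edge of $A$ starts strictly between $v$ and $v'$, since otherwise it would visit
$v'$ twice. There are at most $K_j$ such paths. Now move the $x$ players from $A$
to the unused edge $vv'$. The potential changes by at most
\[(2\gamma)^jH(x)-2^j\gamma^{j-1}\bigl(H(x)-H(K_j)\bigr)
=2^j\gamma^{j-1}\Bigl(H(K_j)-\frac{H(x)}m\Bigr)<0,\]
a contradiction.
\end{proof}

A level-$j$ edge has only one endpoint of level $j$, so the edges given by
Lemma~\ref{lem:warm} are distinct. Their cost is at least
\[\sum_{j<m}2^{m-1-j}(2\gamma)^j\ge\gamma^{m-1}\OPT(T)\ge\frac m6\OPT .\]
Since $K_{j+1}\le(7K_j)^m$, the number of players satisfies
$\log\log K_m=O(m\log m)$. Given $k$, take the largest $m$ with $K_m\le k$ and put
the remaining players at the root. To have one player per non-root vertex, move
surplus players to private leaves attached by edges of cost zero. This proves
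Theorem~\ref{thm:warm}.

The example says nothing about the price of stability, because the path of
level-$0$ edges is itself an equilibrium. The rest of the paper removes the cheap
equilibria.

\section{The Hierarchy of Blocks}\label{sec:blocks}

\paragraph{Intuition.}
We keep the shape of the warm-up, with three changes. Each shortcut is subdivided,
so that probes can load it one short edge at a time. Each part of the decomposition
has many children, so that it is never worthwhile to leave a child and return to it
from the other side. Finally, each part begins with a very short edge, by which the
first probes recognize where the residents are.

\paragraph{Construction.}
From now on $m$ is a sufficiently large integer. We define graphs
$G_0,\dots,G_m$, each with two \emph{poles}, and numbers $b_i$ and $P_i$. The graph
$G_0$ is one edge of length $b_0=1$, and $P_0=2^m$. For $i\ge1$ we use the following
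parameters. Their dependence on $i$ is mostly left implicit.

\begin{center}
\begin{tabular}{ll}
$q=20mP_{i-1}$ & number of children\\
$W=qP_{i-1}$ & bound on the number of players inside the children\\
$Q=4m-1$ & number of sensor families\\
$L=W^{12m+2}$ & number of sensors in a family\\
$B=W^2L$ & number of residents\\
$N=W^3L$ & number of edges on the bypass\\
$Z=WN$ & number of starters\\
$J=Z+QL+N-1$ & number of probes\\
$P_i=W+B+J$ & bound on the number of players, children included
\end{tabular}
\end{center}
Note that $W\ge4^m$. The lengths are
\[D=qb_{i-1},\qquad b_i=\Bigl(1-\frac1m\Bigr)D,\qquad f=\frac D{2P_i},\qquad
\delta=\frac{b_i}N .\]
The graph $G_i$ has poles $u$ and $v$ and consists of three parts.
\begin{enumerate}
\item The \emph{stub} is an edge of length $f$ from $u$ to a vertex $x_0$.
\item The \emph{chain} consists of $q$ copies of $G_{i-1}$, the \emph{children},
joined in series at their poles $x_0,x_1,\dots,x_q=v$.
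\item The \emph{bypass} is a path $u=y_0,y_1,\dots,y_N=v$ whose edges have length
$\delta$.
\end{enumerate}
The copies of $G_i$ inside $G_m$, for $1\le i\le m$, are the \emph{level-$i$
blocks}. They form our hierarchical decomposition. Every block has $B$ players with
terminals $u$ and $v$, called its \emph{residents}.

\paragraph{Analysis.}
The \emph{spine} of $G_0$ is its only edge. The spine of $G_i$ consists of the stub
and the spines of the children. Let $\ell_i$ be its length. The spine of $G_m$
contains the poles of all blocks, so it connects all residents.

\begin{lemma}\label{lem:len}
Every path between the poles of $G_i$ has length between $b_i$ and $\ell_i$, and
$\ell_i\le9b_i$. Every path through the whole chain has length at least $D$.
\end{lemma}

\begin{proof}
A path between the poles is either the bypass, or the stub followed by one
pole-to-pole path in each child. So the bounds on path lengths follow by induction.
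Since $f\le D/m\le q\ell_{i-1}/m$, we have $\ell_i\le(1+1/m)q\ell_{i-1}$. Therefore
$\ell_i/b_i\le\bigl(\frac{m+1}{m-1}\bigr)^i\le9$.
\end{proof}

The total length of the bypasses now plays the role of $\OPT(T)$.

\begin{lemma}\label{lem:sum}
The bypasses of the blocks of $G_m$ are edge-disjoint, and their total length is at
least $m\ell_m/9$.
\end{lemma}

\begin{proof}
Disjointness is immediate. The bypasses of the children of a level-$i$ block have
total length $D\ge b_i$. So the bypasses on each of the $m$ levels have total length
at least $b_m\ge\ell_m/9$.
\end{proof}

\section{The Probes}\label{sec:probes}

\paragraph{Intuition.}
The probes of a block are ranked. They all enter a copy of the block through one
long edge, the trunk, and the probe of rank $j$ is roughly indifferent to entering
when the trunk has $j$ users. Small bonuses decide what happens near this point.

Loader $a$ exits at $y_a$. If the earlier loaders are present, she pays at most
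$\theta=\delta H(N)$ on the bypass, and we give her this amount as a bonus. The
danger is that she keeps her bonus after the residents have moved, when the bypass
is almost free. The trunk is calibrated so that the bonus compensates her for at
most $W$ missing probes of lower rank. The sensors make sure that more than $W$ are
missing. Once the residents have left the chain, the $p$-th sensors of the $Q$
families together pay about $D/p$ for it. This is enough to dislodge almost
$D/(p\theta)$ loaders. Summing over $W^2\le p\le L$, the sensors can offset bonuses
worth almost $D\ln(L/W^2)$. The loaders receive about $N\theta=b_iH(N)$ in total,
which is less, because the bypass is shorter than the chain.

\paragraph{Construction.}
Put $R=6P_m^3\ell_m$ and $\rho=14P_m^4$. Take $\rho$ disjoint copies of $G_m$, called
\emph{replicas}, each with its own residents. Every block $\sigma$ of $G_m$ gets $J$
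probes, which are shared by all replicas. With the parameters of the level $i$ of
$\sigma$, let
\[\theta=\delta H(N),\qquad \tau=\frac{9D}B,\qquad
\Lambda=\frac{\theta J^2}W,\qquad M=\frac N{12m\ln W}.\]
Cut the chain into $4m$ \emph{stretches} of $q/(4m)$ children each, and let $z_r$ be
the vertex between stretches $r$ and $r+1$, for $1\le r\le Q$. A probe has a
\emph{rank} $j\in\{1,\dots,J\}$, an \emph{exit} in $\sigma$, and a \emph{bonus}
$\beta_j$. There are three kinds.
\begin{itemize}
\item There are $Z$ \emph{starters}. They have ranks $1,\dots,Z$, exit $x_0$, and
bonus $\beta_j=f/(B+j-1)$.
\item There are $Q$ families of $L$ \emph{sensors}. A sensor of family $r$ has exit
$z_r$ and bonus $\tau$.
\item There are $N-1$ \emph{loaders}. Loader $a$ has exit $y_a$ and bonus $\theta$.
\end{itemize}
The ranks above $Z$ are assigned in \emph{rounds} $p=1,\dots,L$. Round $p$ begins
with one sensor of each family. If $p\ge W^2$, it continues with the next
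$\lceil M/p\rceil$ loaders in order of index, or with all remaining loaders if there
are fewer. Every loader receives a rank, because
$\sum_{p=W^2}^LM/p\ge M\ln(L/W^2)=N$.

In every replica, attach to the pole $u$ of $\sigma$ a pendant edge of length
$\Lambda$, the \emph{trunk} of $\sigma$. The terminals of each probe are two new
vertices, her source and her sink. For every replica, one edge of length $R$ joins
her source to the free end of the trunk of $\sigma$, and another joins her sink to
her exit. We call these edges \emph{rays}. Finally, a \emph{default edge} of length
\[2R+\frac\Lambda j+\beta_j\]
joins her source to her sink, where $j$ is her rank. This completes the game.

Count all probes, but only the residents of one replica. By induction, a level-$i$
block and its descendants then have at most $P_i$ players, and at most $W$ of them
belong to its proper descendants.

\begin{lemma}\label{lem:par}
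The parameters of every level $i$ satisfy the following.
\begin{enumerate}
\item[(a)] $H(N)\le(12m+6)\ln W<W/4$, \ $W+QL\le4mL\le B$, \ and
$Z\le J\le(1+2/W)Z$.
\item[(b)] $\theta M\le(1-\frac1{2m})D$ \ and \ $M\ge W^2L$.
\item[(c)] $\beta_j\le\tau\le\Lambda/(2J)$ \ and \
$\Lambda/j+\beta_j\le2P_m^2\ell_m$ \ for every rank $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $N=W^{12m+5}$, $W\ge4^m$ and $QL\le N$. For (b), part (a) gives
\[\theta M=\frac{b_iH(N)}{12m\ln W}\le
\Bigl(1-\frac1m\Bigr)\Bigl(1+\frac1{2m}\Bigr)D\le\Bigl(1-\frac1{2m}\Bigr)D,\]
and also $M\ge N/W=W^2L$. For (c), we have $\theta\le DW/(4N)<\tau$ and $f/B<\tau$.
Moreover $\Lambda\ge\delta JZ/W=b_iJ\ge2\tau J$. Finally $\theta\le b_i\le\ell_m$, so
$\Lambda/j+\beta_j\le2\Lambda\le2\ell_mJ^2\le 2P_m^2\ell_m$.
\end{proof}

\paragraph{Analysis.}
Fix an arbitrary equilibrium for the rest of the paper. Rays could in principle
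serve as shortcuts between different parts of the graph. We first show that nobody
uses them in this way.

\begin{lemma}\label{lem:transit}
No terminal of a probe is an interior vertex of any player's path.
\end{lemma}

\begin{proof}
Let $\nu\le P_m$ be the number of probes. Let $I$ be the sum, over the $2\nu$
terminals of probes, of the number of used edges at the terminal. Each terminal
contributes at least $1$, and a terminal that is interior to a path contributes at
least $2$. So it suffices to rule out $I\ge2\nu+1$.

The used rays and default edges cost at least $RI$. A probe can take her default
edge, so she pays at most $2R+2P_m^2\ell_m$. A resident can take her bypass, so she
pays at most $\ell_m$. She contributes to a ray or default edge only if some ray at
her replica is used, and there are at most $I$ such replicas. Hence
\[RI\le\nu(2R+2P_m^2\ell_m)+IP_m\ell_m .\]
If $I\ge2\nu+1$, this gives
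$R\le(2\nu+1)P_m\ell_m+2\nu P_m^2\ell_m\le5P_m^3\ell_m$, which is false.
\end{proof}

Consequently every resident stays in her replica, and every ray and default edge is
used by its owner or by nobody. A probe of $\sigma$ either takes her default edge or
is \emph{present} in exactly one replica. In the second case her path consists of
two rays, the trunk of $\sigma$, and a path in that copy of $G_m$ from $u$ to her
exit. We call this last path her \emph{route}. The route of a resident is her whole
path. The trunk of $\sigma$ in a replica is used exactly by the probes of $\sigma$
present there.

Suppose that $n$ probes of $\sigma$ are present in a replica, and that one of them
has rank $j$ and pays $\kappa$ for her route. She does not prefer her default edge,
so
\begin{equation}\label{eq:in}
\frac\Lambda n+\kappa\le\frac\Lambda j+\beta_j .
\end{equation}

\begin{definition}
A block $\sigma$ is \emph{isolated} if, in every replica, the routes of the players
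of $\sigma$ and of its descendants lie inside $\sigma$, and no other route uses an
edge of $\sigma$. It is \emph{settled} in a replica if its residents there use its
bypass, and \emph{unsettled} otherwise.
\end{definition}

For the rest of this section, $\sigma$ is an isolated block of level $i$. Words such
as ``probe'' and ``resident'' refer to the players of $\sigma$ itself. By
Lemma~\ref{lem:cons}, the residents in a replica all use the same path. If $\sigma$
is unsettled, this path follows the stub and the chain. Also,
\begin{equation}\label{eq:starter}
\text{the route of every present starter is the stub.}
\end{equation}
Indeed, any other route to $x_0$ crosses the whole chain, where all loads are at most
$P_i$. It would cost her at least $D/P_i>f$.

\subsection{Settled Replicas}

\begin{lemma}\label{lem:settled}
If $\sigma$ is settled in a replica, then none of its probes is present there.
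\end{lemma}

\begin{proof}
Suppose that $n\ge1$ probes are present, and let $j^*\ge n$ be their largest rank. By
Lemma~\ref{lem:cons}, every present loader follows the residents along the bypass.
Together with~\eqref{eq:starter}, this shows that the chain is used only by sensors
and by at most $W$ players of descendants. A sensor of family $r$ crosses either
stretches $1,\dots,r$ or stretches $r+1,\dots,4m$. Every path across a stretch has
length at least $D/(4m)$. We distinguish cases by the kind of probe $j^*$.

\emph{Case 1: a starter.} All present probes are starters, so the stub has load at
most $j^*+W$. Probe $j^*$ pays at least $f/(j^*+W)>\beta_{j^*}$ for it. Since
$n\le j^*$, this contradicts~\eqref{eq:in}.

\emph{Case 2: a sensor.} She crosses a stretch, where all loads are at most
$W+QL\le4mL$. So she pays at least $D/(16m^2L)>9D/(W^2L)=\tau$ for her route. Again
this contradicts~\eqref{eq:in}.

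\emph{Case 3: a loader.} Let $p$ be her round, so that $W^2\le p\le L$.
By~\eqref{eq:in} we have $\Lambda/n-\Lambda/j^*\le\theta$, and hence
\[j^*-n\le\frac{\theta nj^*}\Lambda\le\frac{\theta J^2}\Lambda=W .\]
So at most $W$ probes of rank below $j^*$ are absent from the replica. Exactly $p$
sensors of each family have rank below $j^*$. Let $h_r$ of those in family $r$ be
absent. Then $\sum_rh_r\le W<p$, so every family has a present member. By
Lemma~\ref{lem:cons}, the present members of family $r$ share one route. Let
$\kappa_r$ be what each of them pays for it. We estimate $\sum_r\kappa_r$ in two ways.

For the lower bound, note that at most one stretch is crossed by no family. For if
stretches $r<r'$ were both uncrossed, family $r$ could not reach $z_r$. So the edges
of the chain used by sensors have total length at least $QD/(4m)$. An edge $e$ used
by $g\ge1$ families has load at most $W+gp$. It contributes at least
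$gc_e/(W+gp)\ge c_e/(W+p)$ to the sum. Since $p\ge W^2$,
\begin{equation}\label{eq:lower}
\sum_r\kappa_r\ge\Bigl(1-\frac1{4m}\Bigr)\frac D{W+p}
\ge\Bigl(1-\frac1{4m}-\frac1W\Bigr)\frac Dp .
\end{equation}

For the upper bound, let $j_r>Z$ be the largest rank of a present member of family
$r$. She belongs to a round between $p-h_r$ and $p$. Each of these rounds has at most
$4m+M/(p-W)$ probes, so
\[j^*-j_r\le(h_r+1)\Bigl(4m+\frac M{p-W}\Bigr).\]
Applying~\eqref{eq:in} to her, and using $n\le j^*$, we get
\[\kappa_r\le\tau+\frac\Lambda{j_r}-\frac\Lambda{j^*}
\le\tau+\frac\Lambda{Z^2}(j^*-j_r).\]
Now sum over $r$. We have $\sum_r(h_r+1)\le W+4m$, and
$\Lambda/Z^2\le(1+2/W)^2\theta/W$ by Lemma~\ref{lem:par}(a). Thus
\[\sum_r\kappa_r\le Q\tau+\Bigl(1+\frac2W\Bigr)^2\Bigl(1+\frac{4m}W\Bigr)
\,\theta\,\Bigl(4m+\frac M{p-W}\Bigr).\]
The inequalities $W^2\le p\le L\le M/W^2$ give
\[Q\tau\le\frac{36m}{W^2}\cdot\frac Dp,\qquad
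4m\le\frac{4m}{W^2}\cdot\frac Mp,\qquad
\frac M{p-W}\le\frac1{1-1/W}\cdot\frac Mp .\]
With Lemma~\ref{lem:par}(b), we conclude that
\[\sum_r\kappa_r\le\Bigl(1-\frac1{2m}+O\Bigl(\frac mW\Bigr)\Bigr)\frac Dp ,\]
where the implied constant is absolute. As $W\ge4^m$ and $m$ is large, this
contradicts~\eqref{eq:lower}.
\end{proof}

\subsection{Unsettled Replicas}

Call a present loader \emph{direct} if her route is an initial segment of the bypass.
A present loader who is not direct follows the stub and the chain to $v$, and then
walks back along the bypass. The next lemma shows that the loaders sweep the bypass
from $u$, and that the residents would follow them if the sweep were complete.

\begin{lemma}\label{lem:sweep}
If $\sigma$ is unsettled in a replica, then there is an index $a\le N-1$ such that
loaders $1,\dots,a-1$ are present there and direct, and loader $a$ is absent.
\end{lemma}

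\begin{proof}
Regard one resident as loader $N$, with exit $y_N=v$. She is present and not direct.
Let $a\le N$ be the smallest index for which loader $a$ is absent or not direct.
Suppose that she is present, and put $x=N-a$. It suffices to derive a contradiction.

For $t\le a$, the edge $y_{t-1}y_t$ carries loaders $t,\dots,a-1$. So the price of the
direct route for loader $a$ is at most $\delta H(a)\le\delta H(N)$.

Next we bound what she pays. By Lemma~\ref{lem:cons}, no path contains the segment of
the bypass from $u$ to $y_a$. Hence, for $t>a$, the edge $y_{t-1}y_t$ can be used only
by loaders $a,\dots,t-1$ arriving from $v$. Its load is at most $t-a$, so she pays at
least $\delta H(x)$ on the bypass. An edge of the chain can carry only residents,
sensors, players of descendants, and the $x$ loaders $a,\dots,N-1$. Its load is at
most $B+QL+W+x\le2B+x$. Since $D\ge\delta N$, her route costs her at least
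\[\delta\Bigl(H(x)+\frac N{2B+x}\Bigr).\]
If $x<2B$, then $N/(2B+x)>N/(4B)=W/4>H(N)$. If $x\ge2B$, then
\[\frac N{2B+x}\ge\frac N{2x}>\ln\frac Nx\ge H(N)-H(x).\]
In both cases she pays more than $\delta H(N)$, which contradicts
Lemma~\ref{lem:swap}.
\end{proof}

\begin{lemma}\label{lem:block}
An isolated block is settled in every replica, and all its probes take their default
edges.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:settled}, the second statement follows from the first. Suppose that
$\sigma$ is unsettled somewhere. Among the replicas where it is unsettled, let $X$ be
one with the largest number $n\ge0$ of present probes. By Lemma~\ref{lem:sweep}, some
probe is absent from $X$. Let $j$ be the smallest rank of such a probe, so that
$n\ge j-1$.

We claim that $X$ offers probe $j$ a route of price less than $\beta_j$.
\begin{itemize}
\item If she is a starter, the stub carries the residents and $j-1$ starters. Its
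price is at most $f/(B+j)<\beta_j$.
\item If she is a sensor, she can follow the residents to her exit. By
Lemma~\ref{lem:len}, the price is at most $9D/(B+1)<\tau$.
\item If she is a loader, she is loader $a$ of Lemma~\ref{lem:sweep}. The price of the
direct route is at most $\delta H(a)<\theta$.
\end{itemize}
So by moving to $X$ she would pay less than
\begin{equation}\label{eq:offer}
2R+\frac\Lambda{n+1}+\beta_j .
\end{equation}
This is at most the length of her default edge. Therefore she must be present in
another replica $X'$. By Lemma~\ref{lem:settled}, $\sigma$ is unsettled in $X'$, so the
number $n'$ of probes present there satisfies $1\le n'\le n$.

Let $j^*$ be the largest rank present in $X$ or $X'$. Apply~\eqref{eq:in} to that
probe. Her replica has at most $n$ probes, so by Lemma~\ref{lem:par}(c),
\[\frac\Lambda n\le\frac\Lambda{j^*}+\frac\Lambda{2J}\le\frac{3\Lambda}{2j^*}.\]
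Thus $n\ge2j^*/3$, and $n'\le j^*-n\le n/2$. It follows that probe $j$ currently pays
at least
\[2R+\frac{2\Lambda}n\ge2R+\frac\Lambda n+\frac\Lambda J .\]
By Lemma~\ref{lem:par}(c) this exceeds~\eqref{eq:offer}, so she would move to $X$. This
is the desired contradiction.
\end{proof}

\section{From One Block to the Hierarchy}\label{sec:final}

\paragraph{Intuition.}
Once a block is settled, its residents and probes have left its chain. Its children
can then interact only if a player of one child travels around the cycle formed by the
chain, the stub and the bypass. There are too many children for this to be
worthwhile, even if many players do it together.

\paragraph{Analysis.}
We show that isolation passes from each block to the level below it.

\begin{lemma}\label{lem:iso}
If a block of level $i\ge2$ is isolated, then so are its children.
\end{lemma}

\begin{proof}
Let $\sigma$ be the block, fix a replica, and write $P=P_{i-1}$ and $b=b_{i-1}$. Say
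that a player \emph{belongs} to a child if she is a player of that child or of one of
its descendants. At most $P$ players belong to each child. By Lemma~\ref{lem:block},
the chain of $\sigma$ is used only by players who belong to its children. Call such a
player \emph{roaming} if her route is not contained in her child. It suffices to show
that the number $Y$ of roaming players is zero.

Suppose that $Y\ge1$, and consider a roaming player of a child $\sigma'$. Both ends of
her route lie in $\sigma'$, and the route stays in $\sigma$. So it has a subpath $A$
that joins the poles of $\sigma'$ from the outside, and $A$ crosses all the other
$q-1$ children. Every edge of a child has load at most $Y+P$. Hence she pays at least
$(q-1)b/(Y+P)$ for $A$.

We now find a cheaper path between the poles of $\sigma'$, inside $\sigma'$. Any such
path has length at most $9b$ by Lemma~\ref{lem:len}. If $Y\le P$, then any such path
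has price at most $9b\le18Pb/(Y+P)$. If $Y>P$, then at least $Y-P$ roaming players
belong to other children. They all cross $\sigma'$, and by Lemma~\ref{lem:cons} they do
so along one path. Its price is at most
\[\frac{9b}{Y-P+1}\le\frac{18Pb}{Y+P}.\]
Since $q-1>18P$, both cases contradict Lemma~\ref{lem:swap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The top block $G_m$ is isolated by Lemma~\ref{lem:transit}. By Lemma~\ref{lem:iso},
every block is isolated. By Lemma~\ref{lem:block}, every block is settled in every
replica, so every bypass is used. By Lemma~\ref{lem:sum}, the equilibrium costs at
least $\rho m\ell_m/9$.

On the other hand, the spines of the replicas and the default edges connect all
players. There are at most $P_m$ default edges, each of length at most
$2R+2P_m^2\ell_m\le14P_m^3\ell_m$. So
\[\OPT\le\rho\ell_m+14P_m^4\ell_m=2\rho\ell_m .\]
The equilibrium was arbitrary, so the price of stability is at least $m/18$.

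It remains to count the players. On every level, $W=20mP_{i-1}^2\le P_{i-1}^3$ and
$P_i\le2Z=2W^{12m+6}\le P_{i-1}^{40m}$. Hence $\log_2P_m\le m(40m)^m$. The game has at
most $(\rho+1)P_m\le15P_m^5$ players, so their number $k_m$ satisfies
$\log\log k_m=O(m\log m)$. Given $k$, take the largest $m$ with $k_m\le k$, and add
$k-k_m$ players whose two terminals coincide. Then $\log\log k=O(m\log m)$, that is,
$m=\Omega(\log\log k/\log\log\log k)$.
\end{proof}

\end{document}
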